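\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjectureu}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Isoc}{\mathrm{Isoc}}
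\newcommand{\ol}{\overline}
\newcommand{\tube}[2]{\mathopen{]}#1\mathclose{[}_{#2}}

\title{Berthelot's conjecture for projective morphisms, by shrinking tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lazda proved that, for a smooth projective morphism in characteristic $p$, the higher direct images defined by Ogus preserve overconvergence of $F$-isocrystals. We give a short proof within classical rigid geometry. One step of Newton's method shows that the relative de Rham cohomology of a tube does not depend on its radius, and the compactness argument of Cartan and Serre then shows that this cohomology is finite. The same proof gives coherence and base change for relative rigid cohomology over any frame, with or without Frobenius structures.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A familiar way to prove that a cohomology group is finite is to compute it twice, using a large space and a small one, and to observe that restriction from the first to the second is both bijective on cohomology and compact. Rigid cohomology comes with an obvious supply of large and small spaces, namely the tubes of different radii around a variety. The purpose of this article is to show that comparing them is enough to prove Berthelot's conjecture for projective morphisms.

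The conjecture predicts that the cohomology of a smooth proper family $f:X\to S$, with coefficients in an overconvergent $F$-isocrystal $E$, is an overconvergent $F$-isocrystal on $S$. The main theorem of Lazda's article \cite{Laz15} says that when $f$ is projective, Ogus' convergent $F$-isocrystal $\bR^qf_{\conv*}E$ is overconvergent. Lazda deduces it from Caro's work on arithmetic $\mathcal{D}$-modules, after altering the base. Qin \cite{Qin26} has recently given a proof of the conjecture for all smooth proper morphisms, by means of a six functor formalism on analytic stacks.

Our argument is the following. Embed $X$ in $\PP^n_S$, lift its equations $F=(F_1,\dots,F_r)$ to characteristic zero in any way, and consider the tube $\{|F|<\eta\}$ over a strict neighbourhood of the tube of $S$. Because $f$ is smooth, Newton's method gives, on each standard chart, a map which roughly squares $|F|$ and which is joined to the identity by a straight line inside the tube. This map has poles along the boundary of $S$, but they have finite order, so they are harmless on a small enough strict neighbourhood. The cohomology of the tube is therefore independent of $\eta$. Because $f$ is projective, a smaller tube is relatively compact in a larger one, and finiteness follows. Base change is an easy consequence of finiteness.

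We obtain Lazda's theorem in its full generality as Corollary \ref{ofp}. It is deduced from the stronger Theorem \ref{main}, in which Frobenius plays no part. Besides the foundational facts recalled in \S\ref{found}, we use the acyclicity theorems of Tate and Kiehl and the open mapping theorem. We need no $\mathcal{D}$-modules, alterations, full faithfulness theorems, duality or stacks, and the proof of Theorem \ref{main} quotes no finiteness theorem for cohomology. The projective embedding is essential to the argument, and we do not treat general proper morphisms.

\subsection*{Notations and conventions}

We fix a complete discrete valuation ring $\cV$ of mixed characteristic $(0,p)$, with uniformiser $\pi$, fraction field $K$ and perfect residue field $k$. Varieties over $k$ and $\pi$-adic formal $\cV$-schemes are separated and of finite type. Rigid spaces are separated, and are taken in the sense of Tate. Frobenius structures refer to a fixed power of the absolute Frobenius and a fixed lift $\sigma$ of it to $\cV$; this lift is an automorphism. All radii and bounds are chosen in the dense subgroup $|K^\times|^{\mathbb Q}$ of $\mathbb{R}_{>0}$. For a tuple $a=(a_i)$ we write $|a|=\max_i|a_i|$.

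\section{Isocrystals and their push-forwards}\label{found}

This section lists what we take from the foundations of the theory \cite{Ber96,LS07,CT03}. A \emph{pair} $(Y,\ol Y)$ is an open immersion of varieties. A \emph{frame} $(Y,\ol Y,\fY)$ is a pair together with a closed immersion of $\ol Y$ into a formal $\cV$-scheme, which need not be smooth. An object of $\Isoc^\dagger((X,\ol X)/K)$ assigns to each frame $(Y,\ol Y,\fY)$ over $(X,\ol X)$ a coherent $j^\dagger\cO$-module $E_\fY$ on $\tube{\ol Y}{\fY}$, compatibly with pullback.

\subsection{Strict neighbourhoods}\label{strict}
Suppose that $\ol Y\setminus Y$ is the zero locus in $\ol Y$ of a tuple $g$ of functions on $\fY$. For a quasi-compact open $Z\subset\tube{\ol Y}{\fY}$ and $\lambda<1$, put $Z_\lambda=Z\cap\{|g|\ge\lambda\}$. These sets are cofinal among the intersections of $Z$ with strict neighbourhoods of $\tube{Y}{\fY}$. The functor $j^\dagger$ is exact, and coherent $j^\dagger\cO$-modules on $Z$, as well as morphisms between them, are defined over some $Z_\lambda$ \cite[\S\S1.2, 2.1]{Ber96}. For a bounded below complex $\cF$ of abelian sheaves on some $Z_\lambda$ we have
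\begin{equation}\label{colim}
H^q(Z,j^\dagger\cF)=\varinjlim_{\lambda\to1}H^q(Z_\lambda,\cF).
\end{equation}
To see this, apply $j^\dagger$ to an injective resolution and use that cohomology on $Z$ commutes with filtered colimits.

\subsection{The Taylor isomorphism}\label{taylor}
Let $(X,\ol X,\fP)$ be a frame, $\fP\to\fS$ a smooth morphism of smooth formal $\cV$-schemes, and $E\in\Isoc^\dagger((X,\ol X)/K)$. Then $E_\fP=j^\dagger\cE$ for a coherent module $\cE$ with integrable connection on a strict neighbourhood of $\tube{X}{\fP}$. Like any coherent module with connection on a smooth rigid space over $K$, it is locally free. On a strict neighbourhood of the tube of $X$ in $\tube{\ol X}{\fP\times_\fS\fP}$ there is a horizontal isomorphism $p_2^*\cE\cong p_1^*\cE$, which is the identity on the diagonal \cite[\S2.2]{Ber96}.

\subsection{Rigid push-forward}\label{rigpf}
Let $f:(X,\ol X)\to(S,\ol S)$ be a morphism of pairs and $(S,\ol S,\fS)$ a frame. If $\ol X$ is embedded as a closed subscheme of a smooth formal $\fS$-scheme $\fP$, and $u:\tube{\ol X}{\fP}\to\tube{\ol S}{\fS}$ is the projection, then
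\[
\bR f_{\fS,\rig*}E=\bR u_*\big(E_\fP\otimes\Omega^\bullet_{\fP_K/\fS_K}\big).
\]
This does not depend on $\fP$, it is defined by descent when there is no such $\fP$, and it is functorial in all the data. A proper morphism $\ol X'\to\ol X$ extending the identity of $X$ changes neither $\Isoc^\dagger((X,\ol X)/K)$ nor $\bR f_{\fS,\rig*}E$. See \cite[Th\'eor\`eme 2.3.5]{Ber96}, \cite[\S\S6.5, 7.4]{LS07} and \cite[\S10]{CT03}. For a frame $(T,\ol T,\fT)$ over $(S,\ol S)$, we write $\bR f_{\fT,\rig*}E$ for the push-forward formed after pulling $f$ and $E$ back to $(T,\ol T)$.

\subsection{Ogus' push-forward}\label{ogus}
An \emph{enlargement} of $S$ is a flat formal $\cV$-scheme $\fT$ with a morphism to $S$ from its reduced special fibre $T$. Evaluation on the frames $(T,T,\fT)$ defines the restriction functor from overconvergent to convergent isocrystals. A \emph{$p$-adic enlargement} is one equipped with an extension of $T\to S$ to a $k$-morphism $\fT/p\to S$. A convergent $F$-isocrystal is determined by its restriction to $p$-adic enlargements \cite[Proposition 2.18]{Ogu84}.

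Let $X\to S$ be smooth and proper and let $E$ be an $F$-isocrystal. By construction \cite[\S3]{Ogu84}, $\bR^qf_{\conv*}E$ is the convergent $F$-isocrystal whose value on a $p$-adic enlargement $\fT$ is the rational crystalline cohomology of $X\times_S(\fT/p)$ over $\fT$ with coefficients in $E$. Its Frobenius is given by functoriality. Rational crystalline cohomology agrees with convergent cohomology, which by the Poincar\'e lemma is the de Rham cohomology of the tube \cite[Corollary 2.34 and Theorem 2.36]{Shi07a}. Thus, for an affine $p$-adic enlargement $\fT$, there is an isomorphism
\begin{equation}\label{comp}
\Gamma\big(\fT,(\bR^qf_{\conv*}E)_\fT\big)\cong H^q(\fT_K,\bR f_{\fT,\rig*}E),
\end{equation}
functorial in $\fT$, $X$ and $E$. This comparison does not involve the boundary $\ol S\setminus S$. We use it only at the very end, to recognise Ogus' object.

\section{The conjecture and earlier results}

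Consider a morphism of pairs $f:(X,\ol X)\to(S,\ol S)$ satisfying
\begin{equation}\tag{$*$}\label{hyp}
\ol X\to\ol S\text{ is proper},\qquad X=\ol X\times_{\ol S}S,\qquad X\to S\text{ is smooth}.
\end{equation}
No regularity is required of $S$ or $\ol S$. Two of the forms of Berthelot's conjecture distinguished in \cite[\S4]{Laz15} concern us, and we keep their labels.

\begin{conjectureu}[S1]
For $E\in\Isoc^\dagger((X,\ol X)/K)$, the sheaves $\bR^qf_{\fT,\rig*}E$ on the smooth frames over $(S,\ol S)$, together with their base change maps, are the realisations of an object of $\Isoc^\dagger((S,\ol S)/K)$.
\end{conjectureu}

\begin{conjectureu}[OF]
For $E\in F\text{-}\Isoc^\dagger((X,\ol X)/K)$, the convergent $F$-isocrystal $\bR^qf_{\conv*}E$ is the restriction of an object of $F\text{-}\Isoc^\dagger((S,\ol S)/K)$.
\end{conjectureu}

Liftable families were treated by Berthelot \cite{Ber86} and Tsuzuki \cite{Tsu03}. Shiho \cite{Shi07a,Shi07b} proved weaker forms of S1 using log crystalline cohomology and hypercoverings. Lazda \cite{Laz15} proved OF for projective $X\to S$, relying on Caro's theorems on descent along alterations \cite{Car11} and on push-forwards of $\mathcal D$-modules \cite{Car15}. Ertl and Vezzani \cite{EV24} settled the case of constant coefficients by motivic methods. Qin's theorem \cite[Theorem 6.1.1]{Qin26} covers all overconvergent isocrystals and all smooth proper morphisms of varieties. His article also reports an independent proof by D'Addezio, using edged crystalline cohomology.

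The techniques that we combine are old. The compactness argument is due to Cartan, Serre and Schwartz \cite{CS53}, and over an affinoid algebra to Kiehl \cite{Kie67a}; see also \cite[\S1]{KL16}. Lemma \ref{schwartz} is a version of Kiehl's lemma. Newton's method with bounded denominators is familiar from Elkik's work \cite{Elk73}, and integration along homotopies from that of Monsky and Washnitzer \cite{MW68}. Proposition \ref{radius} is close in spirit to Berthelot's fibration theorems \cite[\S1.3]{Ber96}. Cohomology of tubes of a fixed radius appears in \cite{Shi07b} and \cite{CCMT17}. Proving base change by means of a complex of finite free modules is Grothendieck's method for coherent cohomology.

\section{Cohomology of tubes}\label{tubes}

Throughout this section $\fS=\mathrm{Spf}\,R$ with $R=\cV\langle s_1,\dots,s_m\rangle$, and $(S,\ol S,\fS)$ is a frame. We assume that $f$ satisfies \eqref{hyp} and that $\ol X$ is a closed subscheme of $\PP^n_{\ol S}$. We put $\fP=\widehat{\PP}^n_\fS$, and fix $E$ and $\cE$ as in \S\ref{taylor}. Choose
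\begin{itemize}
\item a tuple $h$ generating the ideal $J\subset R$ of $\ol S$;
\item a tuple $g=(g_b)$ in $R$ whose zero locus in $\ol S$ is $\ol S\setminus S$;
\item homogeneous forms $F=(F_1,\dots,F_r)$ in $R[x_0,\dots,x_n]$ which define $\ol X$ modulo $J$.
\end{itemize}
Fix $\epsilon<1$ and set
\[
V=\{|h|\le\epsilon\}\subset\fS_K,\qquad V_\lambda=V\cap\{|g|\ge\lambda\}.
\]
For a rigid space $W$ over $V$ and $\eta<1$, define the open and closed tubes
\[
T_\eta(W)=\{|F|<\eta\}\subset\PP^n_W,\qquad T^+_\eta(W)=\{|F|\le\eta\}\subset\PP^n_W,
\]
where homogeneous coordinates are normalised by $|x|=1$. By \S\ref{strict}, $\cE$ is defined on $T^+_\eta(V_\lambda)$ once $\lambda$ is close enough to $1$, depending on $\eta$. For $W$ over such a $V_\lambda$, we write $\DR$ for the de Rham complex, relative to $W$, of the pullback of $\cE$. We abbreviate $H^q(U,\DR)$ to $H^q(U)$.

Let $B_i\subset\PP^n_W$ be the unit polydisc $\{|x_i|=1\}$, and let $B_I=\bigcap_{i\in I}B_i$ for non-empty $I\subset\{0,\dots,n\}$. Suppose that $W$ is affinoid. Then each $T^+_\rho(W)\cap B_I$ is affinoid, and their union $T_\eta(W)\cap B_I$ over $\rho<\eta$ is quasi-Stein. Coherent sheaves on these spaces therefore have no higher cohomology \cite{Kie67b}.

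\subsection{Changing the radius}

We begin with the Newton step. Fix one of the $g_b$ and one chart, say $x_0=1$, and regard $F$ as a tuple of polynomials in $x=(x_1,\dots,x_n)$.

\begin{lemma}\label{newton}
There is a tuple $\xi=(\xi_1,\dots,\xi_n)$ in $R[1/g_b][x]$ with the following property. For every $C>1$ there exist $\lambda<1<\tau$ such that, over $V\cap\{|g_b|\ge\lambda\}$ and for $|x|\le1$, $|t|\le\tau$, we have
\[
|t\xi|\le C|F(x)|,\qquad |F(x+t\xi)-(1-t)F(x)|\le C\max\big(|F(x)|^2,\epsilon\big).
\]
\end{lemma}

\begin{proof}
Put $P=R[1/g_b][x]$ and $\mathfrak a=JP+(F)^2$. Since $X\to S$ is smooth, the square-zero extension $P/\mathfrak a\to P/(JP+(F))$ of $(R/J)[1/g_b]$-algebras has a section. It sends $x_j$ to $x_j+\xi_j$ for some $\xi_j\in(F)$, and hence $F(x+\xi)\equiv0$ modulo $\mathfrak a$. By Taylor's formula,
\[
F(x+t\xi)\equiv F(x)+t\sum_j\xi_j\frac{\partial F}{\partial x_j}\pmod{\mathfrak aP[t]}.
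\]
Setting $t=1$ shows that the sum is congruent to $-F(x)$. Therefore $F(x+t\xi)\equiv(1-t)F(x)$.

We may thus write each $t\xi_j$ as a $P[t]$-linear combination of the $F_a$, and each entry of $F(x+t\xi)-(1-t)F(x)$ as a $P[t]$-linear combination of the products $F_aF_{a'}$ and the entries of $h$. Only finitely many coefficients occur. On the region in question they are bounded by $(\tau/\lambda)^N$, with $N$ independent of $\lambda$ and $\tau$. It remains to arrange that $(\tau/\lambda)^N\le C$.
\end{proof}

\begin{proposition}\label{radius}
Let $\epsilon<\eta<\eta'<1$. There exists $\lambda<1$ such that, for every quasi-compact $W$ over $V_\lambda$ and every $q$, the restriction map $H^q(T_{\eta'}(W))\to H^q(T_\eta(W))$ is bijective.
\end{proposition}

\begin{proof}
By inserting finitely many intermediate radii, we may assume that $\eta'^2<\eta$. Choose $C>1$ with
\[
\delta:=C\eta'<1,\qquad\theta:=C\max(\eta'^2,\epsilon)<\eta,
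\]
and take $\lambda,\tau$ as in Lemma \ref{newton}, for all the $g_b$ and all the charts at once. In each chart, the pairs $(x,y)$ of points of the unit polydisc over $V$ with $|F(x)|\le\delta$ and $|x-y|\le\delta$ form an open affinoid of $\tube{\ol X}{\fP\times_\fS\fP}$. By \S\ref{strict} we may increase $\lambda$ so that the Taylor isomorphism is defined on the part of this affinoid lying over $V_\lambda$.

By the \v Cech spectral sequence, we may assume that $W$ is affinoid, with $|g_b|\ge\lambda$ on $W$ for a single $b$, and we may replace the tubes by
\[
U_\rho=T_\rho(W)\cap B_I,\qquad U^+_\rho=T^+_\rho(W)\cap B_I,
\]
where, say, $0\in I$. We shall show that $\Gamma(U_{\eta'},\DR)\to\Gamma(U_\eta,\DR)$ is a homotopy equivalence.

Put $\phi(x,t)=\phi_t(x)=x+t\xi$. For $x\in U_{\eta'}$ and $|t|\le\tau$, Lemma \ref{newton} gives
\begin{equation}\label{est}
|\phi_t(x)-x|\le\delta,\qquad|F(\phi_t(x))|\le\max\big(|1-t|\,|F(x)|,\theta\big).
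\end{equation}
By the first inequality $\phi_t(x)$ lies in $B_I$, and the Taylor isomorphism identifies $\phi^*\cE$ horizontally with the pullback of $\cE$ along $(x,t)\mapsto x$. By the second, $\phi_1$ maps $U_{\eta'}$ into $U_\eta$. We obtain a map of complexes
\[
\phi_1^*:\Gamma(U_\eta,\DR)\to\Gamma(U_{\eta'},\DR).
\]
Its two composites with restriction are the endomorphisms $\phi_1^*$ of $\Gamma(U_\zeta,\DR)$ for $\zeta=\eta,\eta'$. We must show that these are homotopic to the identity.

For $\rho<\zeta$ choose $1<\tau_\rho\le\tau$ with $\tau_\rho\rho<\zeta$. By \eqref{est}, $\phi$ maps $U^+_\rho\times\{|t|\le\tau_\rho\}$ into $U_\zeta$. For $\omega\in\Gamma(U_\zeta,\DR)$ we can therefore expand
\[
\phi^*\omega=\sum_{j\ge0}t^j\alpha_j+\sum_{j\ge0}t^j\,dt\wedge\beta_j,\qquad\alpha_j,\beta_j\in\Gamma(U^+_\rho,\DR),
\]
where $\|\alpha_j\|\tau_\rho^j$ and $\|\beta_j\|\tau_\rho^j$ tend to $0$. As $\tau_\rho>1$, the series $\kappa\omega=\sum_j\beta_j/(j+1)$ converges. These sums are compatible as $\rho$ varies, so they define $\kappa\omega\in\Gamma(U_\zeta,\DR)$. The coefficient of $t^j\,dt$ in $\phi^*\nabla\omega=\nabla\phi^*\omega$ is $(j+1)\alpha_{j+1}-\nabla\beta_j$, and $\alpha_0=\omega$. Hence
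\[
\kappa\nabla\omega+\nabla\kappa\omega=\sum_{j\ge1}\alpha_j=\phi_1^*\omega-\omega.\qedhere
\]
\end{proof}

\subsection{Finiteness}

Let $A$ be an affinoid algebra. Write it as a quotient of a Tate algebra, and let $A_0$ be the image of the unit ball. The ring $A_0$ is $\pi$-adically complete and noetherian. A \emph{lattice} in a Banach $A$-module is a bounded open $A_0$-submodule. We call a continuous $A$-linear map $M\to N$ of Banach modules \emph{compact} if $M$ has a lattice whose image in $N/N_0$ is a finite $A_0$-module for every lattice $N_0\subset N$. Since $A_0$ is noetherian, a map induced by a compact map between closed submodules of $M$ and $N$ is again compact.

\begin{lemma}\label{schwartz}
Let $\alpha:M\to N$ and $\beta:Q\to N$ be continuous linear maps of Banach $A$-modules. If $\alpha$ is compact and $N=\alpha(M)+\beta(Q)$, then $N/\beta(Q)$ is a finite $A$-module.
\end{lemma}

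\begin{proof}
Take a lattice $M_0$ as in the definition of compactness, and any lattice $Q_0\subset Q$. By the open mapping theorem, $N_0=\alpha(M_0)+\beta(Q_0)$ is a lattice. The image of $M_0$ in $N/\pi N_0$ is finite, so there are $e_1,\dots,e_l\in N_0$ with
\[
N_0=\textstyle\sum_iA_0e_i+\beta(Q_0)+\pi N_0.
\]
Iterating, and using the completeness of $A_0$ and $Q_0$, we find $N_0=\sum_iA_0e_i+\beta(Q_0)$.
\end{proof}

\begin{proposition}\label{finite}
Let $\epsilon<\eta<1$. There exists $\lambda<1$ such that, for every affinoid $W=\mathrm{Sp}\,A$ over $V_\lambda$ and every $q$, the $A$-module $H^q(T_\eta(W))$ is finite.
\end{proposition}

\begin{proof}
Choose $\epsilon<\eta_1<\eta_2<\eta_3<\eta_4<1$ with $\eta_2=\eta$, and $\lambda$ such that Proposition \ref{radius} applies to any two of these radii. We omit $W$ from the notation. For $\nu=1,2$, let $C_\nu$ be the \v Cech--de Rham complex of the covering of $T^+_{\eta_\nu}$ by the $T^+_{\eta_\nu}\cap B_i$. Let $C_3$ be the \v Cech--de Rham complex of the affinoids
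\[
D_i=\big\{|x_j/x_i|\le|\pi|^{-1}\text{ for all }j,\quad|F_a/x_i^{\deg F_a}|\le\eta_3\text{ for all }a\big\}.
\]
These cover $T^+_{\eta_3}$, since $T^+_{\eta_3}\cap B_i\subset D_i\subset T^+_{\eta_3}$. Restriction gives maps $C_3\to C_2\to C_1$ of complexes of Banach $A$-modules.

We claim that $C_3^q\to C_2^q$ is compact. Write $\eta_3^e=|c|$ with $e\ge1$ and $c\in K$. The algebra of $D_I=\bigcap_{i\in I}D_i$ is a quotient of a Tate algebra $A\langle y\rangle$, whose variables map to the functions $\pi x_j/x_i$ and $(F_a/x_i^{\deg F_a})^e/c$ for $i\in I$. All these functions have supremum norm less than $1$ on $T^+_{\eta_2}\cap B_I$. Now let $\cF$ be a term of $\DR$, and let $m_1,\dots,m_l$ generate $\cF(D_I)$. Then $\sum_jA_0\langle y\rangle m_j$ is a lattice, and the elements $y^\gamma m_j$ tend to $0$ in $\cF(T^+_{\eta_2}\cap B_I)$ as the multi-index $\gamma$ grows. Modulo any lattice in the target, finitely many of them therefore generate the image. This proves the claim.

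Next consider the restriction maps
\[
H^q(T_{\eta_4})\to H^q(C_3)\to H^q(C_2)\to H^q(T_{\eta})\to H^q(C_1)\to H^q(T_{\eta_1}).
\]
By Proposition \ref{radius}, the map $H^q(C_3)\to H^q(T_\eta)$ is surjective and the map $H^q(T_\eta)\to H^q(C_1)$ is injective. Let $Z_\nu\subset C_\nu^q$ be the closed submodule of cocycles, and form the Banach module
\[
Q=\{(z,w)\in Z_2\oplus C_1^{q-1}: z\text{ restricts to }dw\}.
\]
The map $Z_2\to H^q(T_\eta)$ is surjective, and by the injectivity just noted its kernel is the image of $Q$. As $Z_3$ already surjects onto $H^q(T_\eta)$, the images of $Z_3$ and $Q$ span $Z_2$. Since $Z_3\to Z_2$ is compact, Lemma \ref{schwartz} shows that $H^q(T_\eta)=\mathrm{coker}(Q\to Z_2)$ is finite.
\end{proof}

\subsection{Base change}

Fix $\eta$ and $\lambda$ as in Proposition \ref{finite}. For $W$ over $V_\lambda$, let $u_\eta:T_\eta(W)\to W$ be the projection and put $\cH^q_W=\bR^qu_{\eta*}\DR$. We write $\cH^q$ for $\cH^q_{V_\lambda}$.

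\begin{proposition}\label{bc}
The sheaf $\cH^q$ is locally free of finite rank, and $v^*\cH^q\to\cH^q_W$ is an isomorphism for every morphism $v:W\to V_\lambda$.
\end{proposition}

\begin{proof}
For $W=\mathrm{Sp}\,A$ over $V_\lambda$, let $C(A)$ be the alternating \v Cech--de Rham complex of the covering of $T_\eta(W)$ by the $U=T_\eta(W)\cap B_I$. It is a bounded complex of Fr\'echet $A$-modules which computes $H^*(T_\eta(W))$. Let $\cF$ be a term of $\DR$. Since $U$ is quasi-Stein and flat over $W$, the functor $M\mapsto\Gamma(U,\cF\otimes_AM)$ is exact on finite $A$-modules. Taking a presentation of $M$, we see that it equals $\Gamma(U,\cF)\otimes_AM$. Hence the terms of $C(A)$ are flat, and the natural map
\begin{equation}\label{bcmap}
C(A)\otimes_AA'\to C(A')
\end{equation}
is an isomorphism whenever $A'$ is a quotient of $A$.

We claim that \eqref{bcmap} is a quasi-isomorphism for every affinoid $A$-algebra $A'$. Suppose first that $A'=A\langle y\rangle$ is a Tate algebra over $A$. Then $C(A')=C(A)\langle y\rangle$ consists of the power series whose coefficients tend to $0$ in $C(A)$. By Proposition \ref{finite}, there is a quasi-isomorphism $L\to C(A)$ from a bounded above complex of finite free $A$-modules. Its cone is an exact complex of Fr\'echet spaces. By the open mapping theorem, every null sequence of cocycles in the cone is the differential of a null sequence. Hence $L\otimes_AA'=L\langle y\rangle\to C(A')$ is a quasi-isomorphism. So is $L\otimes_AA'\to C(A)\otimes_AA'$, because tensor products preserve quasi-isomorphisms between bounded above complexes of flat modules. This proves the claim for $A\langle y\rangle$. A general $A'$ is a quotient of some $A\langle y\rangle$, and we conclude by tensoring the quasi-isomorphism $C(A)\otimes_AA\langle y\rangle\to C(A\langle y\rangle)$ of flat complexes with $A'$.

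Inclusions of open affinoids are flat. The claim therefore shows that $\cH^q$ is coherent, with sections $H^q(C(A))$ on an open affinoid $\mathrm{Sp}\,A\subset V_\lambda$. For such an $A$, let $\nabla(\partial/\partial s_i)$ act on the coefficients of relative forms in the standard charts. This action commutes with the differential of $C(A)$, since $\nabla$ is integrable and the changes of chart do not involve $s$. It gives $\cH^q$ a connection, and as $V_\lambda$ is smooth, $\cH^q$ is locally free.

Thus $C(A)$ is a bounded complex of flat modules with flat cohomology, and so
\[
H^q(C(A))\otimes_AA'=H^q(C(A)\otimes_AA')=H^q(C(A'))
\]
for every affinoid $A$-algebra $A'$. This is the second assertion.
\end{proof}

\section{Main results}

It remains to let the radius tend to $1$.

\begin{theorem}\label{main}
Let $f:(X,\ol X)\to(S,\ol S)$ satisfy \eqref{hyp}, with $X\to S$ projective, and let $E\in\Isoc^\dagger((X,\ol X)/K)$. For every frame $(T,\ol T,\fT)$ over $(S,\ol S)$, the $j^\dagger\cO$-module $\bR^qf_{\fT,\rig*}E$ is locally free of finite rank. For every morphism $v:(T',\ol T',\fT')\to(T,\ol T,\fT)$ of such frames, the base change map
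\[
v^*\bR^qf_{\fT,\rig*}E\to\bR^qf_{\fT',\rig*}E
\]
is an isomorphism. These sheaves therefore form an object $\bR^qf_{\rig*}E$ of $\Isoc^\dagger((S,\ol S)/K)$, whose formation commutes with base change in $(S,\ol S)$.
\end{theorem}

\begin{proof}
The assertions are local on $\fT$ and $\fT'$, so we take both to be affine. The hypotheses are stable under base change, so we may assume that $(S,\ol S)=(T,\ol T)$. Choose a closed immersion of $\fT$ into $\fS=\widehat{\A}^m_\cV$. Since base change maps are transitive, it is enough to treat $\fT\to\fS$ and $\fT'\to\fS$. We may thus assume that $\fT=\fS$.

As $S$ is quasi-affine, $X$ is a closed subscheme of some $\PP^n_S$. Let $Y$ be its schematic closure in $\PP^n_{\ol S}$. The closure of $X$ in $\ol X\times_{\ol S}Y$ is proper over both $\ol X$ and $Y$, so by \S\ref{rigpf} we may replace $\ol X$ by $Y$. We are now in the situation of \S\ref{tubes}.

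Let $W\subset\tube{\ol T'}{\fT'}$ be an open affinoid. By the maximum principle, $v$ maps $W$ into $V=\{|h|\le\epsilon\}$ for some $\epsilon<1$. Define $W_\mu=W\cap\{|g'|\ge\mu\}$ as in \S\ref{strict}, where $g'$ cuts out $\ol T'\setminus T'$. For each $\lambda<1$ we have $|g'|<1$ at every point of the affinoid $W\cap\{|v^*g|\le\lambda\}$. The maximum principle then gives $v(W_\mu)\subset V_\lambda$ for all $\mu$ close to $1$.

For $\epsilon<\rho<1$ put
\[
M^q_\rho=\varinjlim_{\mu\to1}H^q(T_\rho(W_\mu)),\qquad
N^q_\rho=\varinjlim_{\mu\to1}H^q(T^+_\rho(W_\mu))=H^q(T^+_\rho(W),j^\dagger\DR),
\]
the last equality being \eqref{colim}. The $T^+_\rho(W)$ form an increasing admissible covering of the part over $W$ of the tube of $\ol X\times_{\ol S}\ol T'$ in $\widehat\PP^n_{\fT'}$. Letting $\rho$ run through a sequence tending to $1$, we get the Milnor exact sequence
\[
0\to{\varprojlim_\rho}^1N^{q-1}_\rho\to H^q(W,\bR f_{\fT',\rig*}E)\to\varprojlim_\rho N^q_\rho\to0.
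\]
For $\rho<\rho'$, the restriction maps $N^q_{\rho'}\to M^q_{\rho'}\to N^q_\rho\to M^q_\rho$ show that the two systems have the same $\varprojlim$ and $\varprojlim^1$. By Proposition \ref{radius}, all transition maps of $(M^q_\rho)$ are bijective. Fixing $\eta\in(\epsilon,1)$, and using \eqref{colim} once more, we obtain
\[
H^q(W,\bR f_{\fT',\rig*}E)\cong M^q_\eta=\varinjlim_{\mu\to1}H^q(W_\mu,\bR u_{\eta*}\DR)=H^q(W,j^\dagger\bR u_{\eta*}\DR).
\]
The same holds, compatibly, for every open affinoid of $W$. We sheafify, and use the exactness of $j^\dagger$ and Proposition \ref{bc}, to find
\begin{equation}\label{formula}
(\bR^qf_{\fT',\rig*}E)|_W\cong j^\dagger\cH^q_{W_\mu}\cong j^\dagger v^*\cH^q
\end{equation}
for $\mu$ close to $1$.

Taking $v=\mathrm{id}$ and $W=V$ gives $(\bR^qf_{\fS,\rig*}E)|_V\cong j^\dagger\cH^q$, which is locally free of finite rank. As $\epsilon$ varies, the $V$ cover $\tube{\ol S}{\fS}$ admissibly, so the first assertion follows. The isomorphism \eqref{formula} is built from restrictions and pullbacks of differential forms. It therefore identifies the base change map over $W$ with the canonical isomorphism $v^*j^\dagger\cH^q\cong j^\dagger v^*\cH^q$ of $j^\dagger\cO_W$-modules.
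\end{proof}

Lazda's theorem, that is, Conjecture OF for projective morphisms, now follows.

\begin{corollary}\label{ofp}
Let $f:(X,\ol X)\to(S,\ol S)$ satisfy \eqref{hyp}, with $X\to S$ projective, and let $E\in F\text{-}\Isoc^\dagger((X,\ol X)/K)$. Then $\bR^qf_{\rig*}E$ is naturally an object of $F\text{-}\Isoc^\dagger((S,\ol S)/K)$, and its restriction to $F\text{-}\Isoc(S/K)$ is $\bR^qf_{\conv*}E$.
\end{corollary}

\begin{proof}
Put $G=\bR^qf_{\rig*}E$. Pullback by the absolute Frobenius $\mathrm{Fr}_S$ is transport of structure along $\sigma$, followed by pullback along a morphism of pairs over $k$. By Theorem \ref{main}, $\mathrm{Fr}_S^*G$ is therefore the push-forward attached to the base change of $f$ and $E$ by $\mathrm{Fr}_S$. The relative Frobenius of $(X,\ol X)$ over $(S,\ol S)$ and the Frobenius structure of $E$ now give a morphism of overconvergent isocrystals
\[
\Phi:\mathrm{Fr}_S^*G\to\bR^qf_{\rig*}\mathrm{Fr}_X^*E\cong G.
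\]

Let $\fT$ be an affine $p$-adic enlargement of $S$. By Theorem \ref{main} the cohomology sheaves of $\bR f_{\fT,\rig*}E$ are coherent on the affinoid $\fT_K$, so the right hand side of \eqref{comp} is $\Gamma(\fT_K,G_\fT)$. Since \eqref{comp} is functorial, $(G,\Phi)$ agrees with the $F$-isocrystal $\bR^qf_{\conv*}E$ on $p$-adic enlargements. By \S\ref{ogus}, it only remains to check that $\Phi$ is an isomorphism.

Let $(T,\ol T,\fT)$ be an affine frame over $(S,\ol S)$. A point of $\tube{T}{\fT}$ with residue field $L$ gives an enlargement $\mathrm{Spf}\,\cO_L$ of $S$ mapping to this frame. This enlargement is $p$-adic, because $\cO_L/p$ is an algebra over its perfect residue field. Hence $\Phi$ is bijective on the fibre at every point of $\tube{T}{\fT}$. On an open affinoid $W\subset\tube{\ol T}{\fT}$, the map $\Phi$ comes from a map of vector bundles on some $W_\mu$. The locus where that map is not bijective is Zariski closed and disjoint from $\tube{T}{\fT}$. By the maximum principle it is disjoint from $W_{\mu'}$ for some $\mu'<1$. Thus $\Phi$ is an isomorphism.
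\end{proof}

\begin{remark}
\begin{enumerate}
\item Overconvergent isocrystals glue over open coverings of $S$, and the construction commutes with base change. Corollary \ref{ofp} therefore remains true if $X\to S$ is only projective locally on $S$.
\item If $\ol S$ is proper, then $\bR^qf_{\rig*}E$ depends only on $X\to S$ and $E$. This follows from base change and \S\ref{rigpf}, since any two compactifications are dominated by a third.
\item On a smooth frame, the connection defined by the base change maps is the Gauss--Manin connection \cite{Tsu03}. Our results thus also contain the second corollary of \cite{Laz15}, which assumes that $\fS$ is a smooth lift of $\ol S$ and that $\ol X\to\ol S$ is itself smooth and projective.
\end{enumerate}
\end{remark}

\end{document}
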